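\documentclass[reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor={blue}]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\RR}{\mathcal{R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}

\title[A smooth ergodic closing lemma]{A smooth ergodic closing lemma for Reeb flows of closed contact 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Reeb flows, Birkhoff sections, ergodic closing lemma, periodic Floer homology}
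\subjclass[2020]{37C20, 37J46, 37E30, 53D10}

\begin{document}

\begin{abstract}
The $C^\infty$ closing lemmas that come from embedded contact homology produce closed Reeb orbits approximating the contact volume. We show that singular invariant measures can be approximated too. For a $C^\infty$-generic contact form on a closed 3-manifold with first Betti number at most one, every compact invariant set carries a measure that is a limit of closed orbits, and every ergodic measure whose support is one-dimensional or uniquely ergodic is itself such a limit. On the other 3-manifolds, this holds under a rationality condition on the measure. For a $C^\infty$-generic area-preserving diffeomorphism of any closed surface, every ergodic measure with totally disconnected support is a limit of periodic orbits.

\tableofcontents
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

Closed orbits are the most accessible invariant sets of a flow, and one would like to recover the rest of the dynamics from them. A closed orbit $\gamma$ carries a unique invariant probability measure $\mu_\gamma$. We call a measure a \emph{limit of closed orbits} when it is the weak$^*$ limit of a sequence $\mu_{\gamma_n}$. Poincar\'e asked whether the closed orbits of a typical Hamiltonian system approximate all the bounded ones. Pugh's closing lemma \cite{Pugh} answers the topological version of this question in the $C^1$ topology. The statistical version is Ma\~n\'e's \emph{ergodic closing lemma} \cite{Mane}: every ergodic measure of a $C^1$-generic system is a limit of closed orbits (see also \cite{Arnaud,ABC}). It allows to pass from estimates on closed orbits to estimates on arbitrary invariant sets, and for this reason it is a central tool in the theory of $C^1$ stability.

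The perturbations behind these results are large in every finer topology. For Reeb flows in dimension three, Irie found a different mechanism, based on the spectral invariants of embedded contact homology.

\begin{Thm}[Irie \cite{Irie15,Irie21}]
\label{t:Irie}
For a $C^\infty$-generic contact form $\lambda$ on a closed 3-manifold, the closed Reeb orbits are dense, and the normalized volume $\lambda\wedge d\lambda$ is a limit of convex combinations of the measures $\mu_\gamma$.
\end{Thm}

The analogous statements for area-preserving surface diffeomorphisms were proved in \cite{AI,CPZ,EH,Prasad1}. All these theorems concern the volume. They do not say that a closed orbit passing near a given invariant set of zero volume spends a significant part of its period there. Hyperbolic measures are limits of closed orbits by Katok's theorem \cite{Katok80}, and so are the measures produced by KAM theory and Aubry--Mather theory \cite{Katok82}. Outside such special settings, we are not aware of any $C^\infty$ result that approximates singular measures with zero Lyapunov exponents.

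This paper gives such a result. Our starting point is the following theorem (see also \cite{CDHR}). The Kupka--Smale condition in its statement is $C^\infty$-generic.

\begin{Thm}[Contreras--Mazzucchelli \cite{CM}]
\label{t:CM}
The Reeb flow of a Kupka--Smale contact form on a closed 3-manifold has a Birkhoff section.
\end{Thm}

Let $(N,\lambda)$ be a closed connected contact 3-manifold, with Reeb vector field $X$. We call a compact invariant set \emph{one-dimensional} when it meets every embedded disk transverse to $X$ in a totally disconnected set. Suspensions of odometers, of Denjoy sets, and of arbitrary subshifts are of this kind. An invariant probability measure $\mu$ has an asymptotic cycle $[\mu]\in H_1(N;\R)$, defined by $\langle[\eta],[\mu]\rangle=\int\eta(X)\,d\mu$ for closed 1-forms $\eta$. Let $V\subseteq H_1(N;\R)$ be the span of the classes of the closed Reeb orbits. We call $\mu$ \emph{rational} when $[\mu]$ is, modulo $V$, a real multiple of an integral class. If $V$ has codimension at most one, and in particular if $b_1(N)\leq1$, every invariant measure is rational.

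\begin{MainThm}
\label{t:main}
Let $(N,\lambda)$ be a closed connected contact 3-manifold whose Reeb flow has a Birkhoff section, and let $\mu$ be a rational ergodic measure. There exist contact forms $\lambda_n\to\lambda$ in the $C^\infty$ topology, and closed Reeb orbits $\gamma_n$ of $\lambda_n$, such that $\mu_{\gamma_n}$ converges to a measure carried by $\supp(\mu)$. If $\supp(\mu)$ is one-dimensional or uniquely ergodic, we can require that $\mu_{\gamma_n}\to\mu$.
\end{MainThm}

No hyperbolicity, twist, or arithmetic condition is imposed on the dynamics of $\supp(\mu)$. Together with Theorem~\ref{t:CM}, this gives a generic statement. The residual set does not depend on the invariant set or on the measure.

\begin{Cor}
\label{c:generic}
Let $N$ be a closed connected 3-manifold with $b_1(N)\leq1$. There is a residual subset $\RR$ of the space of contact forms on $N$, with the $C^\infty$ topology, such that the Reeb flow of every $\lambda\in\RR$ has the following properties.
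\begin{itemize}
\item[$(i)$] Every non-empty compact invariant set $\Lambda$ carries a limit of closed orbits. Thus, for every neighborhood $W$ of $\Lambda$ and every $\epsilon>0$, some closed orbit spends a fraction at least $1-\epsilon$ of its period in $W$.
\item[$(ii)$] Every ergodic measure whose support is one-dimensional or uniquely ergodic is a limit of closed orbits.
\end{itemize}
For arbitrary $b_1(N)$, the same holds for the rational ergodic measures in $(ii)$, and for the sets $\Lambda$ that carry a rational ergodic measure in $(i)$.
\end{Cor}

As in the $C^1$ theory, one can then detect a lack of hyperbolicity on closed orbits.

\begin{Cor}
\label{c:exponents}
Let $b_1(N)\leq1$ and $\lambda\in\RR$. Assume that the Reeb flow has an ergodic measure with zero Lyapunov exponents and one-dimensional support, or a non-empty compact invariant set on which all invariant measures have zero Lyapunov exponents. Then it has closed orbits with arbitrarily small Lyapunov exponents.
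\end{Cor}

For surface diffeomorphisms, the proof is simpler and needs no rationality condition.

\begin{MainThm}
\label{t:surfaces}
Let $f$ be a smooth diffeomorphism preserving an area form $\omega$ on a closed connected surface $S$, and let $\mu$ be an ergodic measure with totally disconnected support. There exist $\omega$-preserving diffeomorphisms $f_n\to f$ in the $C^\infty$ topology, each equal to $f$ near $\supp(\mu)$, and periodic orbits of $f_n$ whose measures converge to $\mu$. For a $C^\infty$-generic $f$, every such $\mu$ is a limit of periodic orbits of $f$ itself.
\end{MainThm}

These results fall short of the full ergodic closing lemma in two respects. If $\supp(\mu)$ is neither one-dimensional nor uniquely ergodic, we approximate some measure on $\supp(\mu)$, but we do not prove that it is $\mu$. Moreover, for Reeb flows we do not treat the measures that are not rational.

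The idea of the proof is to change the symplectic form without changing the dynamics. The return map of a Birkhoff section preserves the area $m$ defined by $d\lambda$. It also preserves $\nu=m+s\mu_\Sigma$, where $\mu_\Sigma$ is the measure induced by $\mu$ on the section and $s$ is large. We regard $\nu$ as the area form. A smooth Hamiltonian that is locally constant near the support of $\mu_\Sigma$ generates a smooth flow preserving both $m$ and $\nu$. The periodic orbits that such a perturbation creates are distributed according to $\nu$, and hence mostly according to $\mu_\Sigma$. Since $\nu$ is singular, Floer theory does not apply to it directly. We approximate by smooth area forms, and pass to the limit by means of a bound on the periods that does not depend on the approximation.

Several ingredients are borrowed. The bound on the periods comes from Edtmair and Hutchings' proof of the Weyl law in periodic Floer homology \cite{EH}. Differentiating spectral invariants along a deformation is an idea of Marques, Neves, and Song \cite{MNS} and of Irie \cite{Irie21}. Prasad \cite{Prasad2} used uniform bounds on periods in order to pass to homeomorphisms. Hutchings' knot filtration \cite{Hut16} can be seen as the case in which the added mass lies on a single closed orbit.

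\subsection{Organization of the paper}
Section~\ref{s:preliminaries} collects what we need on invariant measures, mapping tori, Birkhoff sections, and spectral invariants. In Section~\ref{s:closing} we prove a closing lemma in which a singular invariant measure plays the role of the area. We apply it to surface diffeomorphisms in Section~\ref{s:surfaces}, and to Reeb flows in Section~\ref{s:Reeb}.

\section{Preliminaries}
\label{s:preliminaries}

\subsection{Limits of closed orbits}
We fix a distance inducing the weak$^*$ topology on probability measures. The next two lemmas are standard.

\begin{Lemma}
\label{l:slice}
Let $\mu$ be an ergodic measure of a flow or of a homeomorphism on a compact metric space, and let $\VV$ be an open neighborhood of $\mu$. There is a continuous function $u$ with $\int u\,d\mu>0$ such that every invariant probability measure $\rho$ with $\int u\,d\rho\geq0$ belongs to $\VV$.
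\end{Lemma}

\begin{proof}
The invariant probability measures outside $\VV$ form a compact set. By Milman's theorem, this set contains the extreme points of its closed convex hull. Since $\mu$ is extreme among all invariant probability measures, it does not lie in that hull. The Hahn--Banach theorem provides $u$.
\end{proof}

\begin{Lemma}
\label{l:generic}
There is a residual set of contact forms $\lambda$ on $N$ with the following property. If $\lambda_n\to\lambda$, if $\gamma_n$ is a closed Reeb orbit of $\lambda_n$, and if $\mu_{\gamma_n}\to\rho$, then $\rho$ is a limit of closed Reeb orbits of $\lambda$. The same holds for area-preserving diffeomorphisms of a closed surface.
\end{Lemma}

\begin{proof}
Let $\PP(\lambda)$ be the set of measures of those closed orbits that are non-degenerate at their minimal period. Let $(\rho_i)$ be a dense sequence of probability measures. Non-degenerate orbits persist, so the functions $\lambda\mapsto\dist(\rho_i,\PP(\lambda))\in[0,\infty]$ are upper semicontinuous. Their common points of continuity form a residual set.

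Let $\lambda$ be such a point. A given closed orbit can be made non-degenerate by an arbitrarily $C^\infty$-small perturbation that preserves it (see \cite{Robinson,Irie15}). We may therefore assume that $\mu_{\gamma_n}\in\PP(\lambda_n)$. By continuity, $\dist(\rho_i,\PP(\lambda))\leq\dist(\rho_i,\rho)$ for all $i$. Hence $\rho$ lies in the closure of $\PP(\lambda)$. The proof for diffeomorphisms is the same.
\end{proof}

\subsection{Mapping tori}
\label{ss:tori}
Let $f$ be an orientation-preserving homeomorphism of a closed connected oriented surface $S$. Its mapping torus is
\[
Y_f=\big([0,1]\times S\big)\big/\,(1,x)\sim(0,f(x)),
\]
and we denote the first coordinate by $\tau$. A finite $f$-invariant measure $\nu$ has an asymptotic cycle $[f,\nu]\in H_1(Y_f;\R)$, see \cite{Schwartzman}. Its pairing with the class of a continuous map $v:Y_f\to\R/\Z$ is the $\nu$-integral of the increment of $v$ along $[0,1]\times\{x\}$. We call $(f,\nu)$ \emph{rational} when $[f,\nu]$ is a real multiple of an integral class. We shall use the following standard facts.
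\begin{itemize}
\item[(a)] The cycle $[f,\nu]$ is linear in $\nu$. For the counting measure of a periodic orbit $P$, it is the class $[P]$ of the corresponding loop. Its degree, that is, its pairing with $d\tau$, is $\nu(S)$. The classes of degree zero form the image of $H_1(S;\R)$.
\item[(b)] If $f_n\to f$ uniformly, then for large $n$ a uniformly small isotopy joins $f_n$ to $f$, and identifies the homologies of the mapping tori. If all the $f_n$ preserve $\nu$, then $[f_n,\nu]\to[f,\nu]$.
\item[(c)] Let $\beta$ be a closed 1-form on $S$ such that $\nu$ is a smooth area form near $\supp(\beta)$. Let $k$ be the time-one map of the vector field $Z$, supported in $\supp(\beta)$, such that $\iota_Z\nu=\beta$. Then $[f\circ k,\nu]-[f,\nu]$ is, up to sign, the image of the Poincar\'e dual of $[\beta]$.
\end{itemize}

We call two diffeomorphisms $F_0,F$ preserving an area form $\omega$ \emph{equivalent} when they are joined by an isotopy that identifies $[F_0,\omega]$ with $[F,\omega]$.

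\begin{Lemma}
\label{l:equivalent}
If $F$ is equivalent to $F_0$, there is an $\omega$-preserving diffeomorphism $\psi$ such that $F_0^{-1}\psi^{-1}F\psi$ is Hamiltonian.
\end{Lemma}

\begin{proof}
By Moser's theorem, we may assume that the isotopy preserves $\omega$. Let $b\in H^1(S;\R)$ be the flux of the corresponding isotopy from the identity to $F_0^{-1}F$. By (c), $b$ lies in the kernel of $H^1(S;\R)\to H^2(Y_{F_0};\R)$. Hence $b=F_0^*a-a$ for some $a\in H^1(S;\R)$. Let $\psi$ be the end of an area-preserving isotopy with flux $a$. Then
\[
F_0^{-1}\psi^{-1}F\psi=(F_0^{-1}\psi^{-1}F_0)(F_0^{-1}F)\,\psi
\]
is the end of an isotopy with flux $-F_0^*a+b+a=0$.
\end{proof}

\subsection{Birkhoff sections}
\label{ss:sections}
Let $\phi_t$ be the Reeb flow of $(N,\lambda)$. A Birkhoff section is an immersed compact surface $\Sigma\looparrowright N$ with the following properties: its boundary covers a finite union $L$ of closed orbits; its interior is embedded in $N\setminus L$ and transverse to $X$; and every orbit segment of some fixed length meets $\Sigma$. Since $N\setminus L$ is connected, each component of $\Sigma$ is again a Birkhoff section. We therefore assume that $\Sigma$ is connected.

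The first return time $T:\interior(\Sigma)\to(0,\infty)$ is smooth and bounded. The return map $f(x)=\phi_{T(x)}(x)$ is a diffeomorphism of $\interior(\Sigma)$. It preserves the area form $m:=d\lambda|_{\interior(\Sigma)}$, which has finite total mass. Let $S$ be the closed surface obtained by collapsing each boundary circle of $\Sigma$ to a point, called a \emph{puncture}. The map $f$ extends to a homeomorphism of $S$ that permutes the punctures. The map $(\tau,x)\mapsto\phi_{\tau T(x)}(x)$ identifies $N\setminus L$ with the complement in $Y_f$ of the loops through the punctures.

An invariant probability measure $\mu$ with $\mu(L)=0$ induces an $f$-invariant measure $\mu_\Sigma$ on $\interior(\Sigma)$, characterized by
\begin{equation}
\label{e:suspension}
\int_N u\,d\mu=\int_{\interior(\Sigma)}\int_0^{T(x)}u(\phi_t(x))\,dt\,d\mu_\Sigma(x).
\end{equation}
In the same way, the volume $\lambda\wedge d\lambda$ induces $m$.

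\begin{Lemma}
\label{l:finite}
The measure $\mu_\Sigma$ is finite.
\end{Lemma}

\begin{proof}
It is enough to bound the number of times that an orbit in $N\setminus L$ crosses $\Sigma$ in unit time. By compactness, this follows if every point of $\Sigma$ has a neighborhood in $\Sigma$ that short segments of such orbits cross at most once. This is clear at interior points. Near a boundary point, choose flow box coordinates $(t,x_1,x_2)$ with $X=\partial_t$, in which the surface is a graph $x_2=g(t,x_1)$ over a rectangle in $\{x_1\geq0\}$, and its boundary is $\{x_1=x_2=0\}$. Transversality means that $\partial_tg\neq0$ for $x_1>0$. Hence each flow line of the box meets the interior of the graph at most once.
\end{proof}

\subsection{Spectral invariants}
Let $F$ be a diffeomorphism preserving an area form $\omega$ on a closed connected surface $S$ of genus $g$ and area $A$. The form $\omega$ induces a closed 2-form $\omega_F$ on $Y_F$, whose class is Poincar\'e dual to $[F,\omega]$. For a function $H$ on $S$, we define $X_H$ by $\iota_{X_H}\omega=dH$. For $K\in C^\infty(Y_F)$, the kernel of $\omega_F+dK\wedge d\tau$ is spanned by $\partial_\tau+X_{K(\tau,\cdot)}$. An \emph{orbit set} of $K$ of degree $d$ is a sum $\alpha$ of closed orbits of this vector field, with positive integer coefficients, whose total degree is $d$. Given a reference 1-cycle $\alpha_0$ and a 2-chain $Z$ with $\partial Z=\alpha-\alpha_0$, the \emph{action} of $(\alpha,Z)$ is
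\[
\int_Z\omega_F+\int_\alpha K\,d\tau .
\]

We denote by $c_k^{\mathrm{ECH}}(B)$ the ECH capacities of a finite disjoint union $B$ of closed symplectic 4-balls. By \cite{Hut11}, they satisfy
\begin{equation}
\label{e:balls}
c_k^{\mathrm{ECH}}(B)=2\sqrt{k\vol(B)}+o(\sqrt k).
\end{equation}

\begin{Thm}[\cite{EH}, \cite{CPPZ}]
\label{t:PFH}
Assume that $(F,\omega)$ is rational. For arbitrarily large integers $d>g$, there exist a reference cycle of degree $d$, an integer $q\geq1$, and functions $c_j:C^\infty(Y_F)\to\R$, $j\geq0$, with the following properties.
\begin{itemize}
\item[$(i)$] $c_j(K)$ is the action of a pair $(\alpha,Z)$, where $\alpha$ is an orbit set of $K$ of degree $d$.
\item[$(ii)$] $|c_j(K)-c_j(K')|\leq d\,\|K-K'\|_{C^0}$.
\item[$(iii)$] $c_{j+q(d-g+1)}=c_j-qA$.
\item[$(iv)$] If $K\leq K'$, and if a finite disjoint union of balls $B$ embeds symplectically in
\[
\big(\{(s,y)\in\R\times Y_F\ |\ K(y)<s<K'(y)\},\ ds\wedge d\tau+\omega_F\big),
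\]
then $c_j(K')\geq c_{j+k}(K)+c_k^{\mathrm{ECH}}(B)$ for all $j,k\geq0$.
\end{itemize}
\end{Thm}

In the language of Edtmair and Hutchings \cite{EH}, $c_j(K)$ is the spectral invariant of $U^j\sigma$ plus $\int_{\alpha_0}K\,d\tau$, where $\sigma$ is a non-zero class in periodic Floer homology that is $U$-cyclic of order $q$. Points $(i)$ and $(ii)$ are spectrality and Hofer continuity, point $(iii)$ expresses $U$-cyclicity, and point $(iv)$ is their ball packing lemma. Cristofaro-Gardiner, Pomerleano, Prasad, and Zhang \cite{CPPZ} proved that every rational Hamiltonian isotopy class has $U$-cyclic classes of arbitrarily large degree.

\section{Closing with respect to a singular measure}
\label{s:closing}

\subsection{A uniform bound on the period}
The point of the next lemma is that the integer $d$ does not depend on $F$.

\begin{Lemma}
\label{l:uniform}
Let $(F_0,\omega)$ be rational, with $F_0$ and $\omega$ smooth. Let $H\in C^\infty(S)$, let $h_t$ be the flow of $X_H$, and let $\delta,\epsilon>0$. There is an integer $d$ with the following property. For every $F$ equivalent to $F_0$, there exist $t\in[0,\delta]$ and a periodic orbit of $F\circ h_t$, of period at most $d$, on which the average of $H$ is at least
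\[
a:=\frac1A\int_SH\,\omega-\epsilon.
\]
\end{Lemma}

\begin{proof}
Adding a constant, we may assume that $H>0$. Fix a smooth function $\chi\geq0$ supported in $(0,\frac12)$, with integral $1$. The open set
\[
\Omega:=\big\{(s,\tau,x)\in\R\times(0,\tfrac12)\times S\ \big|\ 0<s<\delta\chi(\tau)H(x)\big\},
\]
with the symplectic form $ds\wedge d\tau+\omega$, has volume $\delta\int_SH\,\omega>\delta Aa$. Disjoint Darboux balls fill an arbitrarily large part of this volume. We can therefore fix a non-empty finite disjoint union of balls $B$ that embeds in $\Omega$ and has $\vol(B)>\delta Aa$. For $d>g$, set
\[
n:=d-g+1,\qquad k:=\lfloor\vol(B)\,n^2/A^2\rfloor .
\]
By~\eqref{e:balls}, we have $c_k^{\mathrm{ECH}}(B)-kA/n=d\vol(B)/A+o(d)$. We choose one of the degrees $d$ provided by Theorem~\ref{t:PFH} for $F_0$, large enough so that
\begin{equation}
\label{e:choice}
c_k^{\mathrm{ECH}}(B)-kA/n>d\,\delta\,a .
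\end{equation}

Now let $F$ be equivalent to $F_0$. We conjugate $F$ by the map $\psi$ of Lemma~\ref{l:equivalent}, and replace $H$ by $H\circ\psi$. This does not change $a$, nor $\Omega$ up to symplectomorphism. Thus we may assume that $F_0^{-1}F$ is generated by a Hamiltonian $K_0\in C^\infty(Y_{F_0})$ supported in $\{\frac12<\tau<1\}$. We set
\[
K_t:=K_0+t\chi(\tau)H(x).
\]
The closed orbits of $K_t$ correspond to the periodic orbits of $F\circ h_t$, and the region between the graphs of $K_0$ and $K_\delta$ is $\Omega$.

Since $d$ is fixed, the conclusion of the lemma passes to limits of the maps $F$. We are therefore free to perturb $K_0$. A perturbation near one point of a periodic orbit moves the image of that point in any direction, and does not affect the other points of the orbit. By parametric transversality, we may thus assume that, for each $p\leq d$, the set
\[
M_p:=\big\{(t,x)\in\R\times S\ \big|\ x\text{ has minimal period $p$ for }F\circ h_t\big\}
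\]
is a transversely cut out 1-manifold.

Assume by contradiction that, for all $t\in[0,\delta]$, the average of $H$ is less than $a$ on every periodic orbit of $F\circ h_t$ of period at most $d$. By Sard's theorem, almost every $t$ is a regular value of all the projections $M_p\to\R$. The regular points of these projections are covered by countably many arcs that are graphs over intervals of $t$. By Theorem~\ref{t:PFH}$(i)$, for almost every $t$ the number $c_j(K_t)$ equals the value at $t$ of one of countably many smooth functions. Each of them is the action of a smooth family $(\alpha_t,Z_t)$. Closed orbits are critical points of the action, and $H$ is invariant under $h_t$. Hence the derivative of such a function is
\[
\int_{\alpha_t}\chi(\tau)H\,d\tau=\sum_xH(x)\leq d\,a,
\]
where the sum runs over the $d$ points of $\alpha_t\cap\{\tau=0\}$, counted with multiplicity. The function $t\mapsto c_j(K_t)$ is Lipschitz. On the set where it equals a given smooth function, the two derivatives agree almost everywhere. We conclude that
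\begin{equation}
\label{e:upper}
c_j(K_\delta)-c_j(K_0)\leq d\,\delta\,a,\qquad\forall j\geq0 .
\end{equation}

On the other hand, by Theorem~\ref{t:PFH}$(iii)$, the sequence $\bar c_j:=c_j+jA/n$ is periodic in $j$, with period $qn$. By Theorem~\ref{t:PFH}$(iv)$ and~\eqref{e:choice},
\[
\bar c_j(K_\delta)-\bar c_{j+k}(K_0)\geq c_k^{\mathrm{ECH}}(B)-kA/n>d\,\delta\,a .
\]
Averaging this inequality over $j=0,\dots,qn-1$ contradicts~\eqref{e:upper}.
\end{proof}

\subsection{Singular measures}
We now replace the area form by a measure that is only required to be smooth where the perturbation takes place.

\begin{Prop}
\label{p:closing}
Let $f$ be an orientation-preserving homeomorphism of a closed connected oriented surface $S$. Let $\nu$ be a finite invariant measure, with full support and finitely many atoms, such that $(f,\nu)$ is rational. Let $H\in C^\infty(S)$ be such that $\nu$ is a smooth area form near $\supp(dH)$. Denote by $h_t$ the Hamiltonian flow of $H$ for this form, extended by the identity. Then, for all $\delta,\epsilon>0$, there exist $t\in[0,\delta]$ and a periodic orbit of $f\circ h_t$ on which the average of $H$ is at least
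\[
\frac1{\nu(S)}\int_SH\,d\nu-\epsilon .
\]
\end{Prop}

\begin{proof}
Choose a compact subsurface $G\subseteq S$ with smooth boundary, which contains $\supp(dH)$ in its interior, and near which $\nu$ is a smooth area form. Let $Q_1,\dots,Q_r$ be the closures of the components of $S\setminus G$. On each $Q_i$, the function $H$ is constant and $h_t$ is the identity. Therefore:
\begin{itemize}
\item[$(*)$] every homeomorphism that is the identity on $G$ and preserves each $Q_i$ commutes with $h_t$ and preserves $H$.
\end{itemize}
We write $\nu=\nu_0+\sum_l\epsilon_l\delta_{P_l}$. Here $\nu_0$ is invariant, has full support, and has no atoms, while the $\delta_{P_l}$ are the counting measures of finitely many periodic orbits $P_l\subset S\setminus G$.

\smallskip\noindent\emph{Step 1: smoothing $\nu_0$.}
Choose a smooth area form $\omega_0$ that equals $\nu_0$ near $G$ and satisfies $\omega_0(Q_i)=\nu_0(Q_i)$ for all $i$. We use the Oxtoby--Ulam theorem \cite{OU,Fathi}: on a compact connected manifold, two finite measures of equal mass that have full support, have no atoms, and vanish on the boundary are related by a homeomorphism fixing the boundary pointwise. Applied on each $Q_i$, it gives a homeomorphism as in $(*)$ that sends $\nu_0$ to $\omega_0$. After conjugating $f$ by it, we may assume that $\nu_0=\omega_0$.

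\smallskip\noindent\emph{Step 2: smoothing $f$.}
Every area-preserving homeomorphism of a closed surface is a uniform limit of area-preserving diffeomorphisms (Oh and Sikorav; see \cite{Muller}). Let $F_n\to f$ be such a sequence for $\omega_0$. By facts (a) and (b) of Section~\ref{ss:tori}, the classes $[F_n,\omega_0]-[f,\omega_0]$ have degree zero and tend to zero. By (c), after composing $F_n$ with area-preserving diffeomorphisms that tend to the identity, we may assume that
\[
[F_n,\omega_0]=[f,\omega_0].
\]
Next, we compose $F_n$ with Hamiltonian diffeomorphisms supported in small disks around the points of the $P_l$, in two stages. First, we arrange that $F_n=f$ on each $P_l$. Second, we arrange that $F_n^{p_l}$ is the identity near $P_l$, where $p_l$ is the period of $P_l$. This is possible because every area-preserving germ at a fixed point extends to a Hamiltonian diffeomorphism supported in an arbitrarily small disk. These changes do not affect $[F_n,\omega_0]$, and we let the disks shrink as $n\to\infty$. Thus we still have $F_n\to f$ uniformly.

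\smallskip\noindent\emph{Step 3: smoothing the atoms.}
Take a non-negative smooth 2-form of mass one, supported in a small disk around a point of $P_l$ on which $F_n^{p_l}$ is the identity. The sum of its first $p_l$ images under $F_n$ is an $F_n$-invariant form $\theta_{l,n}$, supported near $P_l$. For large $n$, we have $[F_n,\theta_{l,n}]=[P_l]$. The smooth area form
\[
\omega_n:=\omega_0+\sum_l\epsilon_l\,\theta_{l,n}
\]
is preserved by $F_n$, equals $\nu$ near $G$, and satisfies
\[
\omega_n(Q_i)=\nu(Q_i),\qquad [F_n,\omega_n]=[f,\nu].
\]
We discard finitely many terms, so that all this holds for every $n\geq1$.

\smallskip\noindent\emph{Step 4: passing to the limit.}
By Moser's theorem on each $Q_i$, there are diffeomorphisms $\psi_n$ as in $(*)$, isotopic to the identity, that send $\omega_n$ to $\omega_1$. The diffeomorphisms $\psi_nF_n\psi_n^{-1}$ preserve $\omega_1$, and are rational and pairwise equivalent. Moreover, $\omega_1(S)=\nu(S)$ and $\int H\,\omega_1=\int H\,d\nu$.

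Lemma~\ref{l:uniform} and $(*)$ provide an integer $d$ independent of $n$, numbers $t_n\in[0,\delta]$ and $p_n\leq d$, and points $x_n$ such that
\[
(F_n\circ h_{t_n})^{p_n}(x_n)=x_n,\qquad
\frac1{p_n}\sum_{i=0}^{p_n-1}H\big((F_n\circ h_{t_n})^i(x_n)\big)\geq\frac1{\nu(S)}\int_SH\,d\nu-\epsilon .
\]
Along a subsequence, $p_n$ is constant, $t_n\to t$, and $x_n\to x$. Since $F_n\circ h_{t_n}\to f\circ h_t$ uniformly, the orbit of $x$ is the one we need.
\end{proof}

\section{Area-preserving diffeomorphisms}
\label{s:surfaces}

\begin{proof}[Proof of Theorem~\ref{t:surfaces}]
An ergodic measure with an atom is the measure of a periodic orbit. We may thus assume that $\mu$ has no atoms. Set $\Lambda:=\supp(\mu)$. Let $\VV$ be an open neighborhood of $\mu$, and let $u$ be the function given by Lemma~\ref{l:slice}.

Since $\Lambda$ is compact and totally disconnected, it is covered by finitely many disjoint open sets of arbitrarily small diameter. This has two consequences. First, there is a smooth function $H\leq u$ that is locally constant near $\Lambda$ and has $\int H\,d\mu>0$. Second, every closed 1-form on $S$ is exact near $\Lambda$, and is therefore cohomologous to a form that vanishes near $\Lambda$.

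We fix $s>0$ large enough so that the measure $\nu:=\omega+s\mu$ satisfies $\int H\,d\nu>0$. Rational classes are dense among the classes of degree one. By facts (a) and (c) of Section~\ref{ss:tori}, there are $\omega$-preserving diffeomorphisms $k_n\to\mathrm{id}$ in the $C^\infty$ topology, each equal to the identity near $\Lambda$, such that $(f\circ k_n,\nu)$ is rational.

Near $\supp(dH)$, we have $\nu=\omega$. Hence the flow $h_t$ of Proposition~\ref{p:closing} is the usual Hamiltonian flow of $H$ for $\omega$, and it is the identity near $\Lambda$. The proposition gives $t_n\in[0,1/n]$ and a periodic orbit of
\[
f_n:=f\circ k_n\circ h_{t_n}
\]
on which the average of $H$ is positive. The average of $u$ is then positive as well. The maps $f_n$ converge to $f$ in the $C^\infty$ topology, and each of them equals $f$ near $\Lambda$.

Any limit point $\rho$ of the measures of these orbits is $f$-invariant, and satisfies $\int u\,d\rho\geq0$. Hence $\rho\in\VV$. Since $\VV$ is arbitrary, a diagonal argument proves the first assertion. The second one follows from Lemma~\ref{l:generic}.
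\end{proof}

\section{Reeb flows}
\label{s:Reeb}

The diffeomorphisms $k_n$ of the previous section have non-zero flux, and in general they cannot be realized by a perturbation of the contact form. For Reeb flows, we shall instead achieve rationality by placing atoms on periodic orbits.

From now on, $(N,\lambda)$ is a closed connected contact 3-manifold with a Birkhoff section $\Sigma$, and we use the notation of Section~\ref{ss:sections}. We fix a rational ergodic measure $\mu$ that is not the measure of a closed orbit, and set $\Lambda:=\supp(\mu)$. Then $\mu(L)=0$, and $\mu_\Sigma$ is a non-zero finite measure without atoms. Let $\widehat V\subseteq H_1(Y_f;\R)$ be the span of the classes of the periodic orbits of $f:S\to S$, including the orbits of the punctures. We choose finitely many periodic orbits $P_l$ whose classes span $\widehat V$.

\begin{Lemma}
\label{l:rational}
There are arbitrarily large $s>0$ for which one can choose $\epsilon_l\in(0,1)$ such that the measure
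\begin{equation}
\label{e:nu}
\nu:=m+s\,\mu_\Sigma+\sum_l\epsilon_l\,\delta_{P_l}
\end{equation}
makes $(f,\nu)$ rational.
\end{Lemma}

\begin{proof}
Since $\mu$ is rational, there is $r>0$ such that $r[\mu]\in V+H_1(N;\Q)$. Consider a class $y\in H^1(Y_f;\Q)$ that vanishes on $\widehat V$. In particular, $y$ vanishes on the loops through the punctures. It therefore comes from a rational class with compact support in the complement of these loops, which is $N\setminus L$. We represent the latter class by a closed 1-form $\eta$ with compact support in $N\setminus L$.

As a 1-form on $N$, $\eta$ has rational periods. Its integral is zero on every closed Reeb orbit, including those in $L$. By~\eqref{e:suspension} and Stokes' theorem,
\begin{align*}
\langle y,[f,m]\rangle&=\int_N\eta(X)\,\lambda\wedge d\lambda=\int_N\eta\wedge d\lambda=0,\\
\langle y,[f,\mu_\Sigma]\rangle&=\int_N\eta(X)\,d\mu\in r^{-1}\Q .
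\end{align*}
Since $\widehat V$ is a rational subspace, it follows that
\[
[f,m+s\mu_\Sigma]\in\widehat V+H_1(Y_f;\Q)
\]
for every positive $s\in r\Q$. The sums $\sum_l\epsilon_l[P_l]$ with $\epsilon_l\in(0,1)$ fill an open subset of $\widehat V$, and rational classes are dense in $\widehat V$. We can therefore choose the $\epsilon_l$ so that $[f,\nu]\in H_1(Y_f;\Q)$.
\end{proof}

\begin{Lemma}
\label{l:positive}
Let $u:N\to\R$ be continuous. Assume that one of the following holds.
\begin{itemize}
\item[$(i)$] $\Lambda\cap L=\varnothing$, and $u>0$ on $\Lambda$.
\item[$(ii)$] $\Lambda$ is one-dimensional, and $\int u\,d\mu>0$.
\end{itemize}
Then there exist contact forms $\lambda_n\to\lambda$ in the $C^\infty$ topology, and closed Reeb orbits $\gamma_n$ of $\lambda_n$, such that $\int u\,d\mu_{\gamma_n}>0$.
\end{Lemma}

\begin{proof}
Consider the continuous function
\[
U:\interior(\Sigma)\to\R,\qquad U(x):=\int_0^{T(x)}u(\phi_t(x))\,dt .
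\]
It is bounded, and we fix $C>\sup|U|+1$. We set $\Lambda_\Sigma:=\Lambda\cap\interior(\Sigma)$, and denote by $P$ the finite set of the points of the orbits $P_l$ that are not punctures.

\smallskip\noindent\emph{The Hamiltonian.}
We claim that there is a smooth function $H$ with compact support in $\interior(\Sigma)$, locally constant near $\Lambda_\Sigma\cup P$, such that
\begin{equation}
\label{e:H}
H-C\leq U,\qquad\int(H-C)\,d\mu_\Sigma>0 .
\end{equation}
We first find disjoint compact, relatively open subsets $\Lambda_1,\dots,\Lambda_r\subseteq\Lambda_\Sigma$, and numbers $a_i>-C$, such that
\begin{equation}
\label{e:pieces}
a_i<\min_{\Lambda_i}U,\qquad
\sum_ia_i\,\mu_\Sigma(\Lambda_i)-C\,\mu_\Sigma\Big(\Lambda_\Sigma\setminus\bigcup_i\Lambda_i\Big)>0 .
\end{equation}
In case $(i)$, the set $\Lambda_\Sigma$ is compact and $U>0$ on it. We take $\Lambda_1=\Lambda_\Sigma$ and $a_1=\frac12\min_{\Lambda_1}U$. In case $(ii)$, the space $\Lambda_\Sigma$ is locally compact and totally disconnected, so it has a basis of compact open sets. We can thus choose the $\Lambda_i$ so that they cover all but an arbitrarily small part of the mass of $\mu_\Sigma$, and so that $U$ is almost constant on each of them. By~\eqref{e:suspension}, we have $\int U\,d\mu_\Sigma>0$. Hence~\eqref{e:pieces} holds when $a_i$ is slightly smaller than $\min_{\Lambda_i}U$.

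Now choose disjoint open sets $W_i\subseteq\interior(\Sigma)$ such that $W_i\cap(\Lambda_\Sigma\cup P)=\Lambda_i$ and $U>a_i$ on $W_i$. Let $b_i:W_i\to[0,1]$ be smooth, compactly supported, and equal to $1$ near $\Lambda_i$. The function $H:=\sum_i(a_i+C)\,b_i$ proves the claim.

\smallskip\noindent\emph{The periodic orbits.}
We extend $H$ by zero to $S$. By~\eqref{e:H} and Lemma~\ref{l:rational}, we can fix a measure $\nu$ as in~\eqref{e:nu} such that $(f,\nu)$ is rational and
\[
2c:=\frac1{\nu(S)}\int_S(H-C)\,d\nu>0 .
\]
This measure has full support and finitely many atoms, and it equals $m$ near $\supp(dH)$. Let $h_t$ be the Hamiltonian flow of $H$ for $m$. Proposition~\ref{p:closing} gives $t_n\to0$ and periodic orbits $O_n$ of $f\circ h_{t_n}$ on which the average of $H-C$ is at least $c$. The punctures are permuted by $f\circ h_{t_n}$, and $H-C<0$ there. Therefore $O_n\subset\interior(\Sigma)$.

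\smallskip\noindent\emph{The contact forms.}
Let $W$ be a relatively compact open neighborhood of $\supp(H)$ in $\interior(\Sigma)$, and let $0<\tau_0<\inf_WT$. The map $(\tau,x)\mapsto\phi_\tau(x)$ embeds $[0,\tau_0]\times W$ in $N$ as a flow box, in which $d\lambda=m$. We choose a smooth function $\chi$ supported in $(0,\tau_0)$, with integral $1$. We define
\[
\lambda_t:=\lambda+t\,\chi(\tau)H(x)\,d\tau
\]
in the box, and $\lambda_t:=\lambda$ elsewhere. For small $t$, this is a contact form, and $\lambda_t\to\lambda$ in the $C^\infty$ topology as $t\to0$. In the box, the kernel of
\[
d\lambda_t=m+t\chi\,dH\wedge d\tau
\]
is spanned by $\partial_\tau+t\chi X_H$. Hence the return map of the Reeb flow of $\lambda_t$ to $\interior(\Sigma)$ is $f\circ h_t$. For large $n$, the orbit $O_n$ thus defines a closed Reeb orbit $\gamma_n$ of $\lambda_{t_n}$.

Consider the Reeb arc of $\lambda_t$ from $x\in\interior(\Sigma)$ to $f(h_t(x))$. Outside the box, it coincides with the Reeb arc of $\lambda$ that starts at $h_t(x)$. Inside the box, the two arcs and their speeds differ by $O(t)$. The time integral of $u$ along it is therefore $U(h_t(x))+o(1)$ as $t\to0$, uniformly in $x$. By~\eqref{e:H}, and since $H\circ h_t=H$, the time integral of $u$ along $\gamma_n$ is at least
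\[
\sum_{x\in O_n}\big(H(x)-C-o(1)\big)\geq\#O_n\,\big(c-o(1)\big).
\]
This is positive for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
If $\mu$ is the measure of a closed orbit, there is nothing to prove. Otherwise, we are in the setting of this section. Notice that any limit point $\rho$ of the measures $\mu_{\gamma_n}$ of Lemma~\ref{l:positive} is invariant under the Reeb flow of $\lambda$, and satisfies $\int u\,d\rho\geq0$.

If $\Lambda$ meets $L$, it contains a closed orbit, and the first assertion holds with constant sequences. If not, we apply Lemma~\ref{l:positive}$(i)$ to $u=\epsilon-\dist(\cdot,\Lambda)$. We obtain limit measures $\rho$ with $\int\dist(\cdot,\Lambda)\,d\rho\leq\epsilon$. Letting $\epsilon\to0$, a diagonal argument proves the first assertion. If $\Lambda$ is uniquely ergodic, the limit measure must be $\mu$.

Finally, assume that $\Lambda$ is one-dimensional, and let $\VV$ be an open neighborhood of $\mu$. We apply Lemma~\ref{l:positive}$(ii)$ to the function $u$ of Lemma~\ref{l:slice}. All the resulting limit measures lie in $\VV$. Since $\VV$ is arbitrary, a diagonal argument completes the proof.
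\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:generic}]
Let $\RR$ be the set of Kupka--Smale contact forms that belong to the residual set of Lemma~\ref{l:generic}. It is residual. By Theorem~\ref{t:CM}, Theorem~\ref{t:main} applies to every $\lambda\in\RR$. By Lemma~\ref{l:generic}, the limit measures that it provides are limits of closed orbits of $\lambda$ itself. This proves $(ii)$. Point $(i)$ follows by choosing a rational ergodic measure on $\Lambda$, which always exists when $b_1(N)\leq1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:exponents}]
The top Lyapunov exponent of an invariant probability measure $\rho$ is
\[
\inf_{n\geq1}\frac1n\int\log\|d\phi_n\|\,d\rho .
\]
It is non-negative and upper semicontinuous in $\rho$. Under either assumption, Corollary~\ref{c:generic} gives closed orbits whose measures converge to a measure with zero exponent. Their exponents therefore tend to zero.
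\end{proof}

\end{document}
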